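\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage[bookmarks=false]{hyperref}

\newlist{enumlist}{enumerate}{1}
\setlist[enumlist]{label=\arabic*.,ref=\arabic*,leftmargin=4ex,topsep=0.5ex,itemsep=0.5ex}
\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}

\newcommand{\actson}{\curvearrowright}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
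\newcommand{\bP}{\mathbb{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
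\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf Cartan rigidity and W$^*$-superrigidity\\[0.5ex] for actions of linear groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that a finitely generated linear group is Cartan-rigid if and only if it has no infinite abelian normal subgroup. In particular, the crossed product of any free, ergodic, probability measure preserving action of $\SL(n,\Z)$ has a unique Cartan subalgebra, and $\SL(n,\Z) \actson \T^n$ is virtually W$^*$-superrigid for $n \geq 3$. We also show that many of the orbit equivalence superrigid type III$_0$ actions of Vaes and Verjans are W$^*$-superrigid.
\end{abstract}

\section{Introduction and main results}

A countable group $\Gamma$ is called \emph{Cartan-rigid} if for every free, ergodic, probability measure preserving (pmp) action $\Gamma \actson (X,\mu)$, all Cartan subalgebras of the factor $L^\infty(X) \rtimes \Gamma$ are unitarily conjugate to $L^\infty(X)$. The factor then determines the orbit equivalence relation. So every orbit equivalence (OE) superrigidity theorem for an action of $\Gamma$ turns into a W$^*$-superrigidity theorem, in which the group and the action are recovered from the von Neumann algebra alone.

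The first II$_1$ factors with a unique Cartan subalgebra were found in \cite{OP07}. Nonabelian free groups, and more generally nonelementary hyperbolic groups, were shown to be Cartan-rigid in \cite{PV11,PV12}. The method has two steps. Weak amenability of $\Gamma$ gives a weak compactness property for an arbitrary Cartan subalgebra, see \cite{OP07,Oza10,PV11}. This property is then played against the geometry of $\Gamma$ at infinity.

For lattices of higher rank, the second step was carried out in \cite{BIP18}: their crossed products have at most one \emph{weakly compact} Cartan subalgebra. We refer to \cite{FT26} for an extension to groupoids. The first step is not available, because these lattices are not weakly amenable \cite{Haa86}. It has thus remained open whether $\SL(n,\Z)$, $n \geq 3$, is Cartan-rigid, although the OE superrigidity of many of its actions has been known since \cite{Fur99b}. The recent rigidity theorem for lattices in \cite{OAI26} concerns a different question, namely correspondences between group factors, and is not used here.

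In this paper, we prove weak compactness without any approximation property. This settles the problem for all finitely generated linear groups, over fields of any characteristic.

\begin{letterthm}\label{thm.main}
For a finitely generated linear group $\Gamma$, the following are equivalent.
\begin{enumlist}
\item $\Gamma$ has no infinite abelian normal subgroup.
\item For every trace preserving action $\Gamma \actson (N,\tau)$ on a tracial von Neumann algebra, every amenable regular von Neumann subalgebra $B \subset N \rtimes \Gamma$ satisfies $B \prec N$.
\item $\Gamma$ is Cartan-rigid.
\end{enumlist}
\end{letterthm}

Here $\prec$ denotes Popa's intertwining relation. Finite generation cannot be omitted, as the simple amenable group $\PSL(2,\overline{\F}_p)$ shows. Together with the OE rigidity theorems of Zimmer and Furman, Theorem \ref{thm.main} has the following consequences.

\begin{lettercor}\label{cor.lattices}
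Let $\Gamma$ be a lattice in a nontrivial connected semisimple linear Lie group $G$ without compact factors. All actions below are free, ergodic and pmp.
\begin{enumlist}
\item $\Gamma$ is Cartan-rigid and $L(\Gamma)$ has no Cartan subalgebra.
\item Assume that $G$ is simple of real rank at least $2$. If $L^\infty(Y) \rtimes \Lambda$ is stably isomorphic with $L^\infty(X) \rtimes \Gamma$, then $\Lambda$ is, up to finite index and finite kernel, a lattice in $\operatorname{Ad} G$.
\item Let $n \geq 3$. If $L^\infty(Y) \rtimes \Lambda$ is stably isomorphic with $L^\infty(\T^n) \rtimes \SL(n,\Z)$, then $\Lambda \actson Y$ is virtually conjugate to $\SL(n,\Z) \actson \T^n$.
\item The factors $L(\Z^n \rtimes \SL(n,\Z))$, $n \geq 2$, are pairwise nonisomorphic.
\end{enumlist}
\end{lettercor}

The method also applies beyond the pmp setting. Let $n \geq 3$ be odd, let $\cA \subset \R$ be a finitely generated ring containing an algebraic number outside $\Z$, and let $E(n,\cA) < \SL(n,\cA)$ be generated by the elementary matrices. To an ergodic flow $\R \actson^\al Y$, Vaes and Verjans associate the action
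$$\be(n,\cA,\al) : E(n,\cA) \actson (\R^n \times Y)/\R \; , \quad\text{where}\quad t \cdot (x,y) = (e^{t/n} x, \al_t(y)) \; .$$
They prove in \cite[Corollary B]{VV22} that its associated flow is the adjoint flow $\widehat{\al}$, which can be any ergodic flow. They also prove that it is \emph{OE superrigid (v2)}: every stably orbit equivalent free ergodic action is induced from an action that becomes conjugate to $\be(n,\cA,\al)$ after dividing by a normal subgroup with a fundamental domain. They leave open whether the crossed product $M(n,\cA,\al)$ has a unique Cartan subalgebra. We answer this as soon as $\cA$ is not algebraic, for instance for $\cA = \Z[1/2,\pi]$.

\begin{letterthm}\label{thm.type-III}
If $\cA$ moreover contains a transcendental number, then $M(n,\cA,\al)$ has a unique Cartan subalgebra up to unitary conjugacy. So $\be(n,\cA,\al)$ is W$^*$-superrigid (v2): the above conclusion holds for every free, ergodic, nonsingular action whose crossed product is stably isomorphic with $M(n,\cA,\al)$. Within this family, the factor determines $n$, $\cA$ and the isomorphism class of $\al$.
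\end{letterthm}

We do not know whether Theorem \ref{thm.type-III} holds for rings of algebraic numbers.

The key result is Theorem \ref{thm.gap}, and the idea of its proof is the following. Let $B \subset M = N \rtimes \Gamma$ be amenable and regular. By amenability, $L^2(M)$ sits in a covariant representation of $\Gamma$ acting on a flag variety $Z$, in a way that commutes with the right action of $B$. Group elements that move a flag in general position to a prescribed flag stay near a Weyl sector, which has polynomial growth. So the Fourier multiplier that cuts down to such elements of length at most $n$ costs only a polynomial factor, provided that we test it on vectors that are localized in $Z$. Random products of Schottky elements produce both localization and general position, up to exponentially small errors. Since $B$ is regular, these products can be compensated on the right by normalizers of $B$. A comparison of exponential rates then yields a relative weak compactness in the spirit of \cite{PV11}.

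We prove the geometric facts in Section \ref{sec.geometry} and weak compactness in Section \ref{sec.wc}. In Section \ref{sec.tight}, we adapt the approach of \cite{BIP18} to show that $B$ stays bounded in any given local field. In Section \ref{sec.proofs}, we let the local field vary and prove the main results.

\section{Preliminaries}\label{sec.prelim}

A von Neumann subalgebra $B \subset M$ is \emph{regular} if its normalizer $\cN_M(B) < \cU(M)$ generates $M$. A \emph{Cartan subalgebra} is a regular maximal abelian subalgebra with a faithful normal conditional expectation. We use two facts about intertwining, see \cite{Pop01,Pop03} and, beyond the tracial case, \cite[Theorems 2.3 and 2.5]{HV12}. First, if $N$ is finite and $B \subset N \rtimes \Gamma$ satisfies $B \not\prec N$, there is a net of unitaries in $B$ whose Fourier coefficients all tend to $0$ $*$-strongly, and the converse holds for trace preserving actions. Second, Cartan subalgebras $A,B$ of a factor with $B \prec A$ are unitarily conjugate.

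A \emph{grading} of a tracial von Neumann algebra $(M,\tau)$ by a countable group $\Gamma$ is a family of mutually orthogonal, weakly closed subspaces $(M_\ga)_{\ga \in \Gamma}$ with $M_\ga M_{\ga'} \subset M_{\ga\ga'}$ and $M_\ga^* = M_{\ga^{-1}}$, whose linear span $M_0$ is weakly dense. We write $x = \sum_\ga x_\ga$ for the decomposition of $x \in L^2(M)$ and call $\{\ga \mid x_\ga \neq 0\}$ the support of $x$. For a set $L$, we put $P_L(x) = \sum_{\ga \in \Gamma \cap L} x_\ga$.

Until the end of Section \ref{sec.tight}, we fix a local field $\F$, a linear algebraic $\F$-group $\bG$ whose identity component $\bG^\circ$ is semisimple, and a countable Zariski dense subgroup $\Gamma$ of $G = \bG(\F)$. We denote by $H$ the closure of $\Gamma$ in the locally compact group $G$. A finite extension of $\F$ does not change $H$, so we assume that $\bG^\circ$ is split. The group $G$ is unimodular. We write $|\cdot|$ for its Haar measure and $\lambda$ for its left regular representation.

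\begin{definition}\label{def.saturated}
A grading of $M$ by $\Gamma$ is \emph{approximately saturated} if for every nonempty open $O \subset H$ and $\eps > 0$, there is a contraction $a \in M_0$ with support in $O$ such that $\tau(a^*a) > 1-\eps$ and $a_\ga^* a_{\ga'} = 0$ whenever $\ga \neq \ga'$.
\end{definition}

This holds trivially when every $M_\ga$ contains a unitary, which is the only case needed for Theorem \ref{thm.main}.

Let $M$ be graded by $\Gamma$ and let $B \subset M$ be a von Neumann subalgebra. View $\cG = \cN_M(B)$ as a discrete group, with normal subgroup $\cU(B)$. Consider the $*$-algebra $\cD_0 = M_0 \ot \C[\cG]$ and its completion $\cD = \overline{M_0} \ot_{\max} C^*(\cG)$, where $\overline{M_0} \subset M$ is the norm closure. We define $*$-homomorphisms
\begin{align*}
& \pi : \cD_0 \to B(L^2(M)) : \pi(x \ot v)\xi = x \xi v^* \; ,\\
& \Delta : \cD_0 \to \cD^{**} \ovt B(L^2(G)) : \Delta(x \ot v) = \textstyle\sum_\ga (x_\ga \ot v) \ot \lambda_\ga \; .
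\end{align*}
Conjugation by the unitary $\sum_\ga P_{\{\ga\}} \ot \lambda_\ga$ shows that $\|\sum_\ga x_\ga \ot \lambda_\ga\| = \|x\|$, so that $\|\Delta(x \ot v)\| \leq \|x\|$.

Put $\cN = \Delta(\cD_0)''$ and let $L^2(\cN)$ be its standard bimodule. We omit $\Delta$ when elements of $\cD_0$ act on $L^2(\cN)$, and we write $x$ for $x \ot 1$. The comultiplication of $\lambda(H)'' \cong L(H)$ restricts to a coaction of $H$ on $\cN$. By \cite[Sections 3 and 4]{Vae00}, every coaction is implemented on the standard Hilbert space by a unitary corepresentation that is compatible with the modular conjugation $J$. In our case, this is a unitary $W = \int_H dE(h) \ot \lambda_h$, where $E$ is a spectral measure on $H$ with $J E(L) J = E(L^{-1})$. So for $z = x \ot v$ with $x \in M_\ga$, and for every bounded Borel function $F$ on $H$,
\begin{equation}\label{eq.implementation}
W(z \ot 1)W^* = z \ot \lambda_\ga \; , \quad E(F)(z \xi) = z \, E(F(\ga \, \cdot))\xi \; , \quad E(F)(\xi z) = \bigl(E(F(\cdot \, \ga))\xi\bigr) z \; .
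\end{equation}

The next lemma is a special case of the maximality of the geometric mean of two forms \cite{PW75}.

\begin{lemma}\label{lem.mean}
Let $\Om \in L^2(\cN)$ be a positive vector and let $\vphi$ be a linear functional on $\cD_0$ with $|\vphi(z)| \leq \|z\Om\|$ and $|\vphi(z)| \leq \|z^*\Om\|$ for all $z$. Then $|\vphi(z)|^2 \leq \langle z \Om z^*,\Om\rangle$ for all $z$.
\end{lemma}
\begin{proof}
By the first inequality, $\vphi$ defines a normal functional on $\cN$. By Kaplansky's theorem, both inequalities hold on $\cN$. If $e$ is the support of $\Om$, they give $\vphi(z) = \vphi(eze)$. So we may assume that $\Om$ is cyclic and separating, with modular operator $\nabla$. Take vectors $\eta,\eta'$ of norm at most $1$ with $\vphi(z) = \langle z\Om,\eta\rangle = \langle \nabla^{1/2} z\Om,\eta'\rangle$. Since $\cN\Om$ is a core for $\nabla^{1/2}$, we have $\eta = \nabla^{1/2}\eta'$ and thus $\|\nabla^{1/4}\eta'\| \leq 1$. It follows that $|\vphi(z)|^2 \leq \|\nabla^{1/4}z\Om\|^2 = \langle z\Om z^*,\Om\rangle$.
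\end{proof}

Finally, let $S$ consist of the free generators of a free group and their inverses. Given operators $(R_s)_{s \in S}$ and a reduced word $w = s_1 \cdots s_\ell$, we write $R_w = R_{s_1} \cdots R_{s_\ell}$. We use Bo\.zejko's theorem \cite{Boz89}: if the $R_s$ are contractions on a Hilbert space and $R_{s^{-1}} = R_s^*$, then $w \mapsto \langle R_w \xi,\xi\rangle$ is a positive definite function on the free group for every vector $\xi$.

\section{Schottky sets and Weyl sectors}\label{sec.geometry}

In this section and the next, we assume that $H$ is noncompact. Points 1 and 2 of the following proposition are a Schottky construction as in \cite{AMS95,Ben97}. Point 3 is a counting estimate of the kind used to prove Haagerup inequalities, cf.\ \cite{RRS98}.

\begin{proposition}\label{prop.schottky}
There exist an action of $\Gamma$ on a compact metrizable space $Z$, a finite set $S$ with $|S| \geq 6$ and a fixed point free involution $s \mapsto s^{-1}$, nonempty open sets $O_s \subset H$ with $O_{s^{-1}} = O_s^{-1}$, Borel sets $U_s \subset Z$, subsets $V_s \subset \Gamma$ and a symmetric, relatively compact, open neighborhood $Q$ of $e$ in $G$ with the following properties. Write $\Gamma_s = \Gamma \cap O_s$.
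\begin{enumlist}
\item If $s' \neq s^{-1}$, then $\Gamma_s U_{s'} \subset U_s$ and $V_{s'} \Gamma_s \subset V_s$.
\item For every $z \in Z$, at least two $s \in S$ satisfy $\Gamma_s z \subset U_s$. For every $\ga \in \Gamma$, at least two $s \in S$ satisfy $\ga \Gamma_s \subset V_s$.
\item For every finite $F \subset \Gamma$, there is a polynomial $p$ such that for all $n \geq 1$, $z \in Z$ and $s' \neq s^{-1}$,
$$\bigl| \{\ga \in \Gamma \cap Q^2(F^n \cap V_s)Q^2 \mid z \in \ga U_{s'}\} \, Q \bigr| \leq p(n) \; .$$
\end{enumlist}
\end{proposition}

We first recall some structure theory of $G^\circ = \bG^\circ(\F)$, see e.g.\ \cite[Chapter 8]{BQ16}. Let $A$, $N$ and $N^-$ be the $\F$-points of a split maximal torus and of two opposite maximal unipotent subgroups normalized by it. Let $\Pi$ be the set of simple roots and $\cW$ the Weyl group. For $a \in A$, define the vector $\log|a|$ by $\chi(\log|a|) = \log|\chi(a)|$ for all weights $\chi$. There is a compact subgroup $K$ with $G^\circ = ANK = N^-AK = KA^+K$. The Cartan projection $\kappa(k_1ak_2) = \log|a|$, $a \in A^+$, is a proper map.

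For every $\al \in \Pi$, fix an absolutely irreducible representation $\pi_\al$ on a normed $\F$-space $\cV_\al$ whose highest weight $\chi_\al$ is a positive multiple of the fundamental weight of $\al$. Let $v_\al$ be a highest weight vector and $v_\al^*$ the corresponding coordinate functional. All other weights are obtained from $\chi_\al - \al$ by subtracting simple roots, and one of them differs from $\chi_\al$ by a multiple of $\al$. We use the following standard consequences.
\begin{enumerate}[label=(\alph*),leftmargin=4.5ex,itemsep=0.3ex]
\item $\log\|\pi_\al(g)\| = \chi_\al(\kappa(g)) + O(1)$. So $\kappa(hgh') - \kappa(g)$ is bounded when $h,h'$ stay in a compact set.
\item If $g_n = k_n a_n k_n'$ and $\pi_\al(g_n)$ converges in $\bP(\End \cV_\al)$, the limit has rank one if and only if $\al(\kappa(g_n)) \to \infty$. Its range is then the limit of the lines $k_n[v_\al]$.
\item The open cell $N^-AN \cong N^- \times A \times N$ is the set of all $g$ with $v_\al^*(\pi_\al(g)v_\al) \neq 0$ for every $\al \in \Pi$.
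\end{enumerate}

Put $\Gamma^\circ = \Gamma \cap G^\circ$ and $H^\circ = H \cap G^\circ$. Let $\Theta \neq \emptyset$ be the set of $\al \in \Pi$ for which $\al \circ \kappa$ is unbounded on $\Gamma^\circ$. Since $\Gamma^\circ$ is closed under inverses, $\Theta$ is invariant under the opposition involution. Let $Z_0 \subset \prod_{\al \in \Theta} \bP(\cV_\al)$ be the $G^\circ$-orbit of $z_0 = ([v_\al])_{\al \in \Theta}$. Note that $Z_0 = Kz_0$. Put $\cX = \prod_{\al \in \Theta} \bP(\End \cV_\al)$. We identify elements of $G^\circ$ with their images in $\cX$. For $x \in \cX$ and $z \in \prod_{\al \in \Theta} \bP(\cV_\al)$, we measure general position by
$$t(x,z) = \min_{\al \in \Theta} \frac{\|x_\al z_\al\|}{\|x_\al\| \, \|z_\al\|} \; .$$

\begin{lemma}\label{lem.sector}
For every $\delta > 0$, there is a compact $L \subset G^\circ$ with the following property. If $g \in \Gamma^\circ$, $z \in Z_0$, $k \in K$, $t(g,z) \geq \delta$ and $gz = kz_0$, then $g \in kaL$ for some $a \in A$ with $\log|a| = \kappa(g) + O(1)$. The implied constant only depends on $\delta$.
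\end{lemma}
\begin{proof}
Write $k^{-1}g = auk'$ with $a \in A$, $u \in N$ and $k' \in K$. Then $k'z = z_0$. Put $y = \log|a|$ and $\kappa = \kappa(g)$. The eigenvalues of $\pi_\al(au)$ are bounded by its norm, so that
\begin{equation}\label{eq.eigenvalues}
\chi_\al(wy) \leq \chi_\al(\kappa) + O(1) \quad\text{for all $\al \in \Pi$ and $w \in \cW$.}
\end{equation}
Since $t(g,z) \geq \delta$, we have $\chi_\al(y) = \chi_\al(\kappa) + O(1)$ for $\al \in \Theta$.

Let $\cW' < \cW$ be generated by the reflections in $\Pi \setminus \Theta$. By the definition of $\Theta$, we have $w\kappa = \kappa + O(1)$ for $w \in \cW'$. For any $\be \in \Pi$, the $\cW'$-average of $\chi_\be$ is a linear combination of the $\chi_\al$, $\al \in \Theta$. So the average of $\chi_\be(wy)$ over $w \in \cW'$ equals $\chi_\be(\kappa) + O(1)$. By \eqref{eq.eigenvalues}, the same holds for each term. We conclude that $y = \kappa + O(1)$.

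For every $\al \in \Pi$, the functional $v_\al^* \circ \pi_\al(u) = \chi_\al(a)^{-1} \, v_\al^* \circ \pi_\al(au)$ thus has bounded norm. It takes the value $1$ at $v_\al$. Writing $u \in N^-Ak''$ with $k'' \in K$, this functional is a multiple of $v_\al^* \circ \pi_\al(k'')$. So $|v_\al^*(\pi_\al(k'')v_\al)|$ is bounded below, and $k''$ lies in a compact subset of the open cell. Therefore its $N$-component $u$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.schottky}]
For $x,y \in \cX$, we write $xy \neq 0$ if $x_\al y_\al \neq 0$ for all $\al \in \Theta$. By irreducibility, $xhy \neq 0$ and $xh^{-1}y \neq 0$ are nonempty Zariski open conditions on $h \in \bG^\circ$. So any finite number of them can be satisfied by one $h \in \Gamma^\circ$.

By (b), for every $\al \in \Theta$, the closure of $\Gamma^\circ$ in $\cX$ contains an element whose $\al$-coordinate has rank one. Taking products $xhy$, we find $\ga_n \in \Gamma^\circ$ converging to an element $m^+$ all of whose coordinates have rank one. By (b) and the symmetry of $\Theta$, we may assume that $\ga_n^{-1}$ converges to such an element $m^-$. Replacing $\ga_n$ by $h\ga_n$, we arrange that $m^+m^+ \neq 0$ and $m^-m^- \neq 0$.

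We choose $h_1,h_2,\ldots \in \Gamma^\circ$ inductively such that the elements $m_i^\pm = h_i m^\pm h_i^{-1}$ satisfy $m_i^\pm m_j^\pm \neq 0$ for $i \neq j$ and all signs. Consider the Zariski closed set of those $x \in \cX$ for which no $i \leq j$ satisfies both $m_i^+x \neq 0$ and $xm_i^+ \neq 0$. As long as this set is nonempty, we can choose $h_{j+1}$ so as to make it strictly smaller. It thus becomes empty after finitely many steps. We run this procedure three times in succession.

Let $S$ be the resulting set of pairs $(i,\pm)$, with the involution that changes the sign. Let $z_s$ be the tuple of ranges of $m_s$. By compactness, there is a $\delta > 0$ such that:
\begin{itemize}[leftmargin=4ex,itemsep=0ex,topsep=0.5ex]
\item $t(m_s,z_{s'}) > \delta$ whenever $s' \neq s^{-1}$;
\item for every $z$, at least two $s$ satisfy $t(m_s,z) \geq \delta$;
\item for every $x \in \cX$, at least two $s$ satisfy $t(x,z_s) \geq \delta$.
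\end{itemize}
Take closed neighborhoods $C_s$ of $z_s$ such that $t(m_s,\cdot) > \delta$ on $C_s' = \bigcup_{s' \neq s^{-1}} C_{s'}$. Note that $t(xm_s,\cdot) = t(m_s,\cdot)$ whenever $xm_s \neq 0$. So by compactness, every $g \in G^\circ$ that is close enough to $m_s$ in $\cX$ satisfies
\begin{equation}\label{eq.pingpong}
gz \in C_s \;\;\text{if $t(m_s,z) \geq \delta$,} \qquad t(xg,\cdot) \geq \delta \;\text{on $C_s'$} \;\;\text{if $t(x,z_s) \geq \delta$.}
\end{equation}
Let $O_s$ be the open set of all $g \in H^\circ$ such that $g$ is this close to $m_s$ and $g^{-1}$ is this close to $m_{s^{-1}}$. For $s = (i,\pm)$, it contains $h_i\ga_n^{\pm 1}h_i^{-1}$ when $n$ is large.

Let $Z$ be the compact space of maps $z : \Gamma \to Z_0$ that are equivariant for left translation by $\Gamma^\circ$, with $\Gamma$ acting by right translation. Then $z \mapsto z(e)$ is $\Gamma^\circ$-equivariant. Put $U_s = \{z \in Z \mid z(e) \in C_s\}$. Choose representatives $\sigma_j$ for $\Gamma/\Gamma^\circ$ and let $V_s$ be the set of all $\sigma_j g$ with $g \in \Gamma^\circ$ and $t(g,\cdot) \geq \delta$ on $C_s'$. Points 1 and 2 follow from \eqref{eq.pingpong}.

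Choose $Q \subset G^\circ$ so small that $\sigma_j g \in Q^2V_sQ^2$ implies $t(g,\cdot) \geq \delta/2$ on $C_s'$. Fix $z \in Z$ and write $(\sigma_j^{-1}z)(e) = k_jz_0$ with $k_j \in K$. If $\ga = \sigma_jg$ belongs to the set between braces in point 3, then $\kappa(g) = O(n)$ by (a). By Lemma \ref{lem.sector}, we have $\ga \in \sigma_jk_jaL$ with $\log|a| = O(n)$. These $a \in A$ are covered by $O(n^{|\Pi|})$ translates of a compact subset of $A$. This proves point 3.
\end{proof}

The second geometric ingredient is a form of proper proximality in the sense of \cite{BIP18}.

\begin{proposition}\label{prop.proximal}
There are bounded Borel functions $F_i,F_i' : H \to [0,\infty)$ and nonempty open sets $O_i \subset H$, $1 \leq i \leq r$, such that $\sum_i (F_i - F_i') \geq 1$ and such that the following holds.
\begin{enumlist}
\item For every $\ga \in \Gamma$, we have $F_i(g\ga) - F_i(g) \to 0$ as $g \to \infty$.
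\item For every $\ga \in \Gamma \cap O_i$, we have $F_i(\ga g) \leq F_i'(g)$ for all $g$ outside a compact set.
\end{enumlist}
\end{proposition}
\begin{proof}
Let $Y$ be the disjoint union of the $\bP(\cV_\al)$, $\al \in \Theta$. For $g \in H^\circ$, choose $g = kak' \in KA^+K$ in a Borel way. Let $\mu_g$ be the probability measure on $Y$ that is proportional to $\sum_{\al \in \Theta} (1+\al(\kappa(g))) \, \delta_{k[v_\al]}$. The total mass of this sum tends to infinity as $g \to \infty$ in $H^\circ$. By (a) and (b), we get that $\mu_{hgh'} - h\mu_g \to 0$ weak$^*$ as $g \to \infty$, for all $h,h' \in \Gamma^\circ$. Put $\mu_{g\sigma} = \mu_g$, where $\sigma$ runs through representatives for $\Gamma^\circ \backslash \Gamma$. This defines $\mu_g$ on $H$, and the same convergence holds for $h \in \Gamma^\circ$ and $h' \in \Gamma$.

There is no $\Gamma^\circ$-invariant probability measure on $\bP(\cV_\al)$. Indeed, by strong irreducibility, it would vanish on proper projective subspaces. A sequence with a rank one limit would then push it to a Dirac measure, which is absurd. The Hahn--Banach theorem thus gives $f_1,\ldots,f_r \in C(Y,\R)$ and $\ga_i \in \Gamma^\circ$ with $\sum_i (f_i - f_i \circ \ga_i) \geq 2$. Adding constants, we have $f_i \geq 0$. Put $F_i(g) = \mu_g(f_i)$, $F_i'(g) = \mu_g(f_i \circ \ga_i) + 1/r$ and $O_i = \{h \in H^\circ \mid \|f_i \circ h - f_i \circ \ga_i\|_\infty < 1/r\}$.
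\end{proof}

\section{Weak compactness without weak amenability}\label{sec.wc}

Let $(M,\tau)$ have an approximately saturated grading by $\Gamma$ and let $B \subset M$ be amenable and regular. We use the notation of Section \ref{sec.prelim} and Proposition \ref{prop.schottky}.

Call $z \in \cD_0$ \emph{elementary} if it is a convex combination of elements $x_j \ot v_j$, where the $x_j \in M_0$ are contractions and the $v_j \in \cG$ all lie in the same coset of $\cU(B)$. Products and adjoints of elementary elements are elementary. For a finitely supported probability measure $\nu$ on the elementary elements, define the contractions
$$T_\nu = \int \pi(z) \, d\nu(z) \;\;\text{on $L^2(M)$} \qquad\text{and}\qquad \cT_\nu : \xi \mapsto \int z \xi z^* \, d\nu(z) \;\;\text{on $L^2(\cN)$.}$$
Both constructions turn convolutions into products and respect adjoints.

\begin{theorem}\label{thm.gap}
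There are $\eps_0,\delta_0 > 0$ such that $\|\cT_\nu\| \geq \delta_0$ for every $\nu$ with $T_\nu \geq 0$ and $\langle T_\nu 1,1\rangle > 1-\eps_0^2$.
\end{theorem}

We start by constructing a covariant representation. Fix a point $o \in Z$ and represent $C(Z)$ on $L^2(M)$ by $\phi \mapsto \sum_\ga \phi(\ga o)P_{\{\ga\}}$. Let $\cC$ be the C$^*$-algebra generated by these operators and by $M_0$. Since $B$ is amenable, there is a conditional expectation of $B(L^2(M))$ onto the commutant of the right action of $B$. It is the identity on $M$. Let $\cK \supset L^2(M)$ be the minimal Stinespring dilation of its restriction to $\cC$.

The right action of $B$ lifts to an action on $\cK$ that commutes with $\cC$. The projection $e : \cK \to L^2(M)$ commutes with $M_0$ and with this right action. The spectral measure $\chi$ of $C(Z)$ on $\cK$ satisfies
$$x \, \chi(U) = \chi(\ga U) \, x \quad\text{for all $x \in M_\ga$ and Borel sets $U \subset Z$.}$$

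Fix a symmetric, nonnegative $f \in C_c(G)$ with support in $Q$ and $\int f = 1$. For $\zeta \in \cK$, there is a normal positive functional $\om_\zeta$ on $\cN$ such that for $x \in M_\ga$,
$$\om_\zeta(x \ot v) = \langle x\zeta v^*,\zeta\rangle \, \langle \lambda_\ga f,f\rangle \;\;\text{if $v \in \cU(B)$,} \qquad \om_\zeta(x \ot v) = 0 \;\;\text{otherwise.}$$
Indeed, it suffices to induce the representation on $\cK$ from $\cU(B)$ to $\cG$ and to use the vector $\zeta \ot f$.

For a finite set $\Sigma \subset \Gamma$, put $\psi_\Sigma = f * 1_{Q\Sigma Q} * f$. This function takes values in $[0,1]$, equals $1$ on $\Sigma$ and vanishes outside $Q^2\Sigma Q^2$. For $x \in M_0$, write $m_\Sigma(x) = \sum_\ga \psi_\Sigma(\ga)x_\ga$. Note that $m_\Sigma(x)^* = m_{\Sigma^{-1}}(x^*)$. In the next two lemmas, $F \subset \Gamma$ is a finite symmetric set and $p$ is the polynomial of Proposition \ref{prop.schottky}.

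\begin{lemma}\label{lem.one-sided}
Let $s' \neq s^{-1}$, $\Sigma \subset F^n \cap V_s$ and $\zeta \in \chi(U_{s'})\cK$. For every $z = \sum_j x_j \ot b_j$ with $x_j \in M_0$ and $b_j \in \cU(B)$, we have
$$\Bigl\|\sum_j m_\Sigma(x_j) \, \zeta \, b_j^*\Bigr\|^2 \leq p(n) \, \om_\zeta(z^*z) \; .$$
\end{lemma}
\begin{proof}
Put $\zeta_\ga = \sum_j (x_j)_\ga \zeta b_j^*$. Then $\zeta_\ga \in \chi(\ga U_{s'})\cK$. The vector $\widetilde{\zeta} = \sum_\ga \zeta_\ga \ot \lambda_\ga f$ of $L^2(G,\cK)$ satisfies $\|\widetilde{\zeta}\|^2 = \om_\zeta(z^*z)$.

For $h \in G$, let $D(h)$ be the union of the sets $\ga U_{s'}$ over all $\ga \in \Gamma \cap Q^2\Sigma Q^2$ with $h \in \ga Q$. Given $\eta \in \cK$, put $\widetilde{\eta}(h) = (f * 1_{Q\Sigma Q})(h) \, \chi(D(h))\eta$. By point 3 of Proposition \ref{prop.schottky}, every point of $Z$ belongs to $D(h)$ for a set of $h$ of measure at most $p(n)$. So $\|\widetilde{\eta}\|^2 \leq p(n)\|\eta\|^2$.

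Whenever $(f * 1_{Q\Sigma Q})(h) \, f(\ga^{-1}h) \neq 0$, we have $\ga U_{s'} \subset D(h)$. Therefore, $\langle\widetilde{\zeta},\widetilde{\eta}\rangle = \sum_\ga \psi_\Sigma(\ga)\langle\zeta_\ga,\eta\rangle$. The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem.two-sided}
Let $s' \neq s^{-1}$, $t' \neq t^{-1}$ and $\Sigma \subset F^n \cap V_s \cap V_t^{-1}$. Let $\zeta \in \chi(U_{s'})\cK$ and $\zeta' \in \chi(U_{t'})\cK$ have norm at most $1$. Denote by $\Om \in L^2(\cN)$ the positive vector that implements $\om_\zeta + \om_{\zeta'}$. If $z = \sum_j x_j \ot v_j$ and all $v_j$ lie in the same coset of $\cU(B)$, then
$$\Bigl|\sum_j \langle m_\Sigma(x_j) \, (e\zeta) \, v_j^*,e\zeta'\rangle\Bigr|^2 \leq p(n) \, \langle z\Om z^*,\Om\rangle \; .$$
\end{lemma}
\begin{proof}
Let $u\cU(B)$ be this coset. Define a linear functional on $\cD_0$ by $\vphi(x \ot v) = \langle m_\Sigma(x)(e\zeta)v^*,e\zeta'\rangle$ if $v \in u\cU(B)$, and $\vphi(x \ot v) = 0$ otherwise.

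Take $y \in \cD_0$ and let $y_0 = \sum_j y_j \ot ub_j$ be its part in $M_0 \ot \C[u\cU(B)]$. Then $\vphi(y) = \langle \sum_j m_\Sigma(y_j)\zeta b_j^*,(e\zeta')u\rangle$. Since distinct cosets are orthogonal for $\om_\zeta$, Lemma \ref{lem.one-sided} gives
$$|\vphi(y)|^2 \leq p(n) \, \om_\zeta(y_0^*y_0) \leq p(n) \, \om_\zeta(y^*y) \leq p(n) \, \|y\Om\|^2 \; .$$
The functional $y \mapsto \overline{\vphi(y^*)}$ has the same form, with $(\Sigma,u,\zeta,\zeta')$ replaced by $(\Sigma^{-1},u^*,\zeta',\zeta)$. So also $|\vphi(y)|^2 \leq p(n)\|y^*\Om\|^2$, and we can apply Lemma \ref{lem.mean}.
\end{proof}

\begin{lemma}\label{lem.random}
Let $a_s \in M_0$ be contractions with support in $O_s$ and put $q = 1-1/|S|$. Let $w = s_1 \cdots s_j$ be a uniformly distributed reduced word of length $j \geq 1$. For all $\xi \in L^2(M)$,
$$\bE \, \|(1-\chi(U_{s_1})) \, a_w\xi\|^2 \leq q^{j-1}\|\xi\|^2 \quad\text{and}\quad \bE \, \|(1-P_{V_{s_j}})(\xi a_w)\|^2 \leq q^{j-1}\|\xi\|^2 \; .$$
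\end{lemma}
\begin{proof}
Put $D_s = \{z \in Z \mid \Gamma_s z \subset U_s\}$. Since $a_s$ maps $\chi(D_s)\cK$ into $\chi(U_s)\cK$, we have $a_s^*(1-\chi(U_s))a_s \leq 1-\chi(D_s)$. Fix $s'$. By Proposition \ref{prop.schottky}, the sets $D_s$ with $s \neq s'^{-1}$ all contain $U_{s'}$, and together they cover $Z$. So the average of $1-\chi(D_s)$ over these $s$ is at most $q(1-\chi(U_{s'}))$. Given $s_2,\ldots,s_j$, the letter $s_1$ is uniform in $S \setminus \{s_2^{-1}\}$. The first inequality thus follows by induction. The second is proven in the same way, using right multiplication and the sets $\{\ga \in \Gamma \mid \ga\Gamma_s \subset V_s\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.gap}]
We first make the choices that do not depend on $\nu$. Fix $0 < c \leq 1/36$ with $q^{1/4} \leq e^{-c}$. Fix $0 < \eps_0 < 1/5$ with $(1-5\eps_0)^4 \geq e^{-c/2}$ and an integer $D \geq 1$ with $e^{cD/2} > 144$.

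The grading is approximately saturated and $B$ is regular. By Kaplansky's theorem, we can thus choose contractions $a_s \in M_0$ with support in $O_s$ and contractions $r_s \in \operatorname{span}\cG$ such that
$$\Re\tau(a_sr_s^*) \geq 1-\eps_0 \; , \quad a_{s^{-1}} = a_s^* \; , \quad r_{s^{-1}} = r_s^* \; .$$
Take $C_0 \geq 1$ such that every $r_s$ is a linear combination of elements of $\cG$ whose coefficients have $\ell^1$-norm at most $C_0$. We prove the theorem with $\delta_0 = e^{-cD/2}/(16 \, C_0^{4D})$.

Now fix $\nu$ as in the statement and write $T = T_\nu$ and $\cT = \cT_\nu$. Write each element in the support of $\nu$ as a convex combination of elements $x \ot v$, as in the definition. Let $F \subset \Gamma$ be a finite symmetric set that contains the neutral element and the supports of all these $x$ and of all $a_s$. We let $k \to \infty$ and put $n = Dk$. Implied constants below may depend on $\nu$, but not on $k$.

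\smallskip\noindent{\bf Step 1: a lower bound.} Consider the polynomial
$$\Phi_k(t) = \sum_{j=k}^{2k}\binom{2k}{j}t^j(1-t)^{2k-j} \; .$$
On $[0,1]$, we have $0 \leq \Phi_k(t) \leq \min\{1,4^kt^k\}$ and, by Markov's inequality for the binomial distribution, $1-\Phi_k(t) \leq 2(1-t)$. Put $\xi_k = \Phi_k(T)1$. Since $T$ is also a contraction of $M$ for the operator norm, we get that
\begin{equation}\label{eq.xi}
\xi_k \in M \; , \quad \|\xi_k\| \leq 9^k \; , \quad \|\xi_k\|_2 \leq 1 \; , \quad \|\xi_k-1\|_2 \leq 2\eps_0 \; .
\end{equation}
Moreover, $\xi_k = T^k\eta_k$ with $\|\eta_k\|_2 \leq 4^k$.

Define the contractions $R_s\xi = a_s\xi r_s^*$ on $L^2(M)$. By Bo\.zejko's theorem, $w \mapsto \langle R_w\xi_k,\xi_k\rangle$ is positive definite. Its value at the neutral element is at most $1$ and its real part on $S$ is at least $1-5\eps_0$. By Jensen's inequality, its expected value after $2n$ steps of the simple random walk is at least $(1-5\eps_0)^{2n} \geq e^{-cn/4}$.

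Each step of the walk increases the word length with probability at least $5/6$. By Hoeffding's inequality, the final length is less than $n$ with probability at most $e^{-n/36} \leq e^{-cn}$. Denote by $A_\ell$ the average of $R_w$ over the reduced words of length $\ell$, which is a self-adjoint operator. For large $k$, we thus find an even $\ell \in [n,2n]$ with $\langle A_\ell\xi_k,\xi_k\rangle \geq e^{-cn/4}/2$. Since $\xi_k = T^k\eta_k$, it follows that
\begin{equation}\label{eq.lower}
\langle T^{2k}A_\ell\xi_k,A_\ell\xi_k\rangle = \|T^kA_\ell\xi_k\|_2^2 \geq \tfrac{1}{4} \, 16^{-k}e^{-cn/2} \; .
\end{equation}

\smallskip\noindent{\bf Step 2: localization.} Choose independently two uniform reduced words $w,w'$ of length $\ell$ and an elementary element $z$ with law $\nu^{*2k}$. Given $z$, choose a term $x \ot v$ according to its convex decomposition. Cut the words in halves, $w = w_1w_2$ and $w' = w_1'w_2'$, and put
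$$y = a_{w_1'}^* \, x \, a_{w_1} \; , \quad \rho = r_w^* \, v^* \, r_{w'} \; , \quad \xi = a_{w_2}\xi_k \; , \quad \xi' = a_{w_2'}\xi_k \; .$$
Then $y$ and $\rho$ are contractions, $y$ has support in $F^{4n}$, and the left hand side of \eqref{eq.lower} equals $\bE\langle y\xi\rho,\xi'\rangle$.

Let $s,t$ be the last letters of $w_1,w_1'$ and let $s',t'$ be the first letters of $w_2,w_2'$. Define
$$\Sigma = F^{4n} \cap V_s \cap V_t^{-1} \; , \quad \zeta = \chi(U_{s'})\xi \; , \quad \zeta' = \chi(U_{t'})\xi' \; .$$
Note that $\|y-m_\Sigma(y)\|_2 \leq \|(1-P_{V_s})y\|_2 + \|(1-P_{V_t})y^*\|_2$. We apply Lemma \ref{lem.random} to each of the four half words, conditioning on $x$ and on the other full word. It follows that $\|\xi-\zeta\|$, $\|\xi'-\zeta'\|$ and $\|y-m_\Sigma(y)\|_2$ all have expectation $O(e^{-cn})$. Now write
\begin{align*}
\langle y\xi\rho,\xi'\rangle - \langle m_\Sigma(y)(e\zeta)\rho,e\zeta'\rangle = \; & \langle y(\xi-e\zeta)\rho,\xi'\rangle + \langle (e\zeta)\rho,(y-m_\Sigma(y))^*\xi'\rangle \\
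& + \langle m_\Sigma(y)(e\zeta)\rho,\xi'-e\zeta'\rangle \; .
\end{align*}
The first term is bounded by $\|\xi-\zeta\|$. The second is bounded by $9^k\|y-m_\Sigma(y)\|_2$, because $\xi' \in M$ has operator norm at most $9^k$ by \eqref{eq.xi}. By Lemma \ref{lem.one-sided}, the third is bounded by $p(4n)^{1/2}\|f\|_2\|\xi'-\zeta'\|$. We may assume that $p \geq 1$ and conclude that
\begin{equation}\label{eq.localized}
\langle T^{2k}A_\ell\xi_k,A_\ell\xi_k\rangle = \bE\langle m_\Sigma(y)(e\zeta)\rho,e\zeta'\rangle + O\bigl(p(4n) \, 9^ke^{-cn}\bigr) \; .
\end{equation}

\smallskip\noindent{\bf Step 3: the localized term.} Condition on $w$ and $w'$. This fixes $\Sigma$, $\zeta$, $\zeta'$ and the vector $\Om$ of Lemma \ref{lem.two-sided}, which satisfies $\|\Om\|^2 \leq 2\|f\|_2^2$. Expand $r_w = \sum_i c_iu_i$ and $r_{w'} = \sum_j c_j'u_j'$ with $u_i,u_j' \in \cG$ and $\sum_{i,j}|c_ic_j'| \leq C_0^{4n}$. Fix $i,j$ and put $d = a_{w_1} \ot u_i$ and $d' = a_{w_1'} \ot u_j'$.

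For every $z$, the element $d'^*zd$ is elementary. Applying Lemma \ref{lem.two-sided} to it gives
$$\bigl|\bE\bigl(\langle m_\Sigma(y)(e\zeta)u_i^*v^*u_j',e\zeta'\rangle \bigm| z\bigr)\bigr|^2 \leq p(4n) \, \langle z(d\Om d^*)z^*,d'\Om d'^*\rangle \; .$$
The vectors $d\Om d^*$ and $d'\Om d'^*$ do not depend on $z$. So the average of the right hand side over $z$ equals $p(4n)\langle\cT^{2k}(d\Om d^*),d'\Om d'^*\rangle$, which is at most $p(4n)\|\cT\|^{2k}\|\Om\|^2$. Using the Cauchy--Schwarz inequality and summing over $i,j$, we find that the expectation in \eqref{eq.localized} is $O(p(4n)C_0^{4n}\|\cT\|^k)$.

Together with \eqref{eq.lower} and $n = Dk$, this gives
$$\bigl(e^{-cD/2}/16\bigr)^k = O\Bigl(p(4Dk)\bigl((9e^{-cD})^k + (C_0^{4D}\|\cT\|)^k\bigr)\Bigr) \; .$$
Take $k$'th roots and let $k \to \infty$. Since $9e^{-cD} < e^{-cD/2}/16$, we get that $\|\cT\| \geq \delta_0$.
\end{proof}

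Because $\delta_0$ does not depend on $\nu$, we can apply Theorem \ref{thm.gap} to high convolution powers. This produces almost invariant vectors. The left action of $M_0$ on $L^2(\cN)$ need not be normal, and the last inequality in the following corollary makes up for this.

\begin{corollary}\label{cor.wc}
There is a constant $C$ such that for every integer $l \geq 1$ and $0 < \eps < 1$, there is an $\eps' > 0$ with the following property. For $1 \leq j \leq l$, let $v_j \in \cG$ and $b_j \in \cU(B)$, and let $x_j,y_j \in M_0$ be contractions with $\|x_j-v_j\|_2 \leq \eps'$ and $\|y_j-b_j\|_2 \leq \eps'$. Let $h \in M_0$ be positive with $\tau(h) \leq 1$. Then there is a unit vector $\xi \in L^2(\cN)$ such that for all $j$,
$$\|(x_j \ot v_j)\xi(x_j \ot v_j)^*-\xi\| \leq \eps \; , \quad \|(y_j \ot b_j)\xi-\xi\| \leq \eps \; , \quad \langle h\xi,\xi\rangle \leq C(\tau(h)+\eps) \; .$$
\end{corollary}
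\begin{proof}
Let $t > 0$ be small, depending only on $l$ and $\eps$. Put $\eps' = t\eps$, $\theta = \tau(h)+\eps$ and $a = (1+th)^{-1}$. Let $\nu_0$ be the uniform measure on the $2l+1$ elementary elements $1$, $x_j \ot v_j$ and $(1+y_j \ot b_j)/2$. Define $T_1\xi = T_{\nu_0}(a\xi)$ and $\cT_1\xi = \cT_{\nu_0}(a\xi a)$. We have
$$\|T_11\|_2 \geq \Re\langle T_11,1\rangle \geq \tau(a)-\eps' \geq 1-t\theta \; .$$
With $m = \lfloor\eps_0^2/(3t\theta)\rfloor$, Jensen's inequality gives $\langle(T_1^*T_1)^m1,1\rangle \geq (1-t\theta)^{2m} > 1-\eps_0^2$. Approximating $a$ in norm by contractions in $M_0$, we get from Theorem \ref{thm.gap} that $\|\cT_1\|^{2m} \geq \delta_0$. So $\|\cT_1\| > 1-C_1t\theta$, where $C_1$ only depends on $\eps_0$ and $\delta_0$.

Take a unit vector $\xi_0$ with $\|\cT_1\xi_0\| \geq 1-C_1t\theta$ and put $\xi_1 = a\xi_0a$. Then $\|a\xi_0\| \geq \|\xi_1\| \geq 1-C_1t\theta$. Since $t \, aha = a-a^2 \leq 1-a^2$, we find that
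$$\langle h\xi_1,\xi_1\rangle \leq \langle aha \, \xi_0,\xi_0\rangle \leq t^{-1}(1-\|a\xi_0\|^2) \leq 2C_1\theta \; .$$
For small $t$, the vector $\xi = \xi_1/\|\xi_1\|$ thus satisfies the last inequality with $C = 4C_1$.

Also, $\|\cT_{\nu_0}\xi\| \geq 1-2C_1t$. The vector $\cT_{\nu_0}\xi$ is the average of $2l+1$ vectors in the unit ball, one of which is $\xi$. By uniform convexity, their distances to $\xi$ tend to $0$ with $t$, uniformly in all data. In particular, $\|(1+y_j \ot b_j)\xi/2\|$ is close to $1$, so that $(y_j \ot b_j)\xi$ is close to $\xi$. This gives the first two inequalities.
\end{proof}

\section{Boundedness of amenable regular subalgebras}\label{sec.tight}

\begin{theorem}\label{thm.tight}
Let $(M,\tau)$ have an approximately saturated grading by $\Gamma < G$, with the center of $M$ contained in $M_e$. Let $B \subset M$ be amenable and regular. For every $\eps > 0$, there is a compact $L \subset G$ such that $\|b-P_L(b)\|_2 < \eps$ for all $b \in \cU(B)$.
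\end{theorem}

When $H$ is compact, there is nothing to prove, so we assume that it is not. We first show that $\cU(B)$ cannot escape to infinity altogether.

\begin{lemma}\label{lem.no-escape}
There is a compact $L \subset G$ such that $\inf_{b \in \cU(B)}\|P_L(b)\|_2 > 0$.
\end{lemma}
\begin{proof}
Assume the contrary. Take $F_i,F_i',O_i$, $1 \leq i \leq r$, as in Proposition \ref{prop.proximal}. Let $\eta > 0$ be small. We write $\approx$ for equality up to an error that tends to $0$ with $\eta$, uniformly in all the choices below.

Choose $a_i \in M_0$ as in Definition \ref{def.saturated}, with support in $O_i$ and $\tau(1-a_ia_i^*) < \eta^2$. Choose $v_1,\ldots,v_l \in \cG$ and scalars $c_{ij}$ with $\|a_i-\sum_jc_{ij}v_j\|_2 < \eta$. Put $\Lambda = 1+\sum_{i,j}|c_{ij}|$ and $\eps = (\eta/\Lambda)^4$. Adding terms with coefficient zero, we may assume that $l \geq 1/\eps$. Let $\eps' \leq \eps$ be given by Corollary \ref{cor.wc} and choose contractions $x_j \in M_0$ with $\|x_j-v_j\|_2 \leq \eps'$. Then $d_i = a_i-\sum_jc_{ij}x_j$ satisfies $\|d_i\|_2 \leq 2\eta$.

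Define the operators $R_i$ on $L^2(\cN)$ by
$$R_i\xi = \sum_j c_{ij} \, (1 \ot v_j)^* \, \xi \, (x_j \ot v_j) \; .$$
They have norm at most $\Lambda$ and commute with the left action of $M_0$. Since the $x_j$ and $a_i$ have finite support, \eqref{eq.implementation} and Proposition \ref{prop.proximal} give a compact $L \subset H$ such that for all $i$,
\begin{equation}\label{eq.L}
\|[R_i,E(F_i)] \, (1-E(L))\| \leq \eta \quad\text{and}\quad a_i^*E(F_i)a_i \leq E(F_i')+\|F_i\|_\infty E(L) \; .
\end{equation}
For the second inequality, note that $a_i^*E(F_i)a_i = \sum_\ga (a_i)_\ga^*(a_i)_\ga \, E(F_i(\ga \, \cdot))$ and that $M_e$ commutes with $E$.

Choose $f_1,f_2 \in L^2(G)$ such that $\phi(g) = \langle f_1,\lambda_gf_2\rangle$ is compactly supported, takes values in $[0,1]$ and equals $1$ on $L$. For $y \in M_0$, define the positive element
$$h(y) = \|f_2\|_2^2\sum_\ga\langle\lambda_\ga f_1,f_1\rangle \, (y^*y)_\ga \in M_0 \; ,$$
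which has trace $\|f_1\|_2^2\|f_2\|_2^2\|y\|_2^2$. For $\xi \in L^2(\cN)$, we have $E(\phi)\xi = (1 \ot f_2^*)W^*(\xi \ot f_1)$. By \eqref{eq.implementation},
\begin{equation}\label{eq.hy}
\|yE(\phi)\xi\|^2 \leq \|f_2\|_2^2 \, \|W(y \ot 1)W^*(\xi \ot f_1)\|^2 = \langle h(y)\xi,\xi\rangle \; .
\end{equation}

Put $L' = (\supp\phi)(\supp\phi)^{-1}$. By our assumption, we can successively choose $b_j \in \cU(B)$ and contractions $y_j \in M_0$ with $\|y_j-b_j\|_2 \leq \eps'$ such that the elements $y_{ij} = P_{L'}(y_i^*y_j)$, $1 \leq i < j \leq l$, are as small as we like in $\|\cdot\|_2$. We make them so small that $h_0 = \eps^{-2}\sum_{i<j}h(y_{ij})$ has trace at most $\eta^2$. Let $\xi$ be the vector that Corollary \ref{cor.wc} gives for
$$h = h_0+\sum_{i=1}^r(d_i^*d_i+d_id_i^*+1-a_ia_i^*) \; .$$
Since $\tau(h) \leq (9r+1)\eta^2$, we have $\langle h\xi,\xi\rangle \approx 0$. We may thus assume that $\langle h\xi,\xi\rangle \leq 1$.

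We claim that $\|E(L)\xi\| \leq 2\eta/\Lambda$. Put $\xi_j = (y_j \ot b_j)E(\phi)\xi$. For $i<j$, we get from \eqref{eq.implementation} and \eqref{eq.hy} that $|\langle\xi_j,\xi_i\rangle| \leq \|y_{ij}E(\phi)\xi\| \leq \eps$. So the average of the $\xi_j$ has norm at most $(2\eps)^{1/2}$. Since $\|(y_j \ot b_j)^*\xi-\xi\| \leq (2\eps)^{1/2}$, we also have $|\langle\xi_j,\xi\rangle-\langle E(\phi)\xi,\xi\rangle| \leq (2\eps)^{1/2}$ for all $j$. Therefore, $\|E(L)\xi\|^2 \leq \langle E(\phi)\xi,\xi\rangle \leq 2(2\eps)^{1/2}$, which proves the claim.

With $z_j = x_j \ot v_j$, both $\|z_j\xi-\xi z_j\|$ and $\|z_j^*\xi-\xi z_j^*\|$ are at most $(2\eps)^{1/2}$. Since $d_i\xi \approx 0$ and $d_i^*\xi \approx 0$, it follows that $a_i\xi \approx R_i\xi$ and $a_i^*\xi \approx R_i^*\xi$. By the claim and \eqref{eq.L}, we have $[R_i,E(F_i)]\xi \approx 0$. So,
\begin{align*}
\langle E(F_i)a_i\xi,a_i\xi\rangle &\approx \langle R_iE(F_i)\xi,a_i\xi\rangle = \langle E(F_i)\xi,a_iR_i^*\xi\rangle \\
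&\approx \langle E(F_i)\xi,a_ia_i^*\xi\rangle \approx \langle E(F_i)\xi,\xi\rangle \; .
\end{align*}
By \eqref{eq.L}, the left hand side is at most $\langle E(F_i')\xi,\xi\rangle+4\eta^2\|F_i\|_\infty$. Summing over $i$ and taking $\eta$ small, this contradicts $\sum_i(F_i-F_i') \geq 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.tight}]
We use the convexity argument behind Popa's intertwining theorem. Embed $M$ into $M \ovt (L^\infty(G) \rtimes \Gamma)$ by $x \mapsto \sum_\ga x_\ga \ot u_\ga$. Let $\widehat{M}$ be generated by $M$ and $L^\infty(G)$. The Haar measure defines a semifinite trace $\Tr$ on $\widehat{M}$, and for Borel sets $C,C' \subset G$,
\begin{equation}\label{eq.trace}
\|1_{C'} \, b \, 1_C\|_{2,\Tr}^2 = \sum_\ga\|b_\ga\|_2^2 \, |\ga C \cap C'| \quad\text{for all $b \in M$.}
\end{equation}
Right translation gives a trace preserving action of $G$ on $\widehat{M}$. Considering Fourier coefficients, we see that its fixed point algebra is $M$.

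Let $z$ be the join of all finite trace projections in $B' \cap \widehat{M}$. It is $G$-invariant and commutes with $\cG$. So $z$ belongs to the center of $M$, and hence to $M_e$. Fix a compact $C \subset G$ with $|C| > 0$.

Assume that $z \neq 1$. Then Lemma \ref{lem.no-escape} applies to $B(1-z) \subset M(1-z)$ and gives a compact set $L$. By \eqref{eq.trace}, the elements $b1_Cb^*(1-z)$, $b \in \cU(B)$, have inner product with $1_{LC}$ bounded away from zero. The element of minimal norm in their closed convex hull in $L^2(\widehat{M},\Tr)$ is thus nonzero, and it commutes with $B$. One of its spectral projections contradicts the definition of $z$.

So $z = 1$ and there is a net of finite trace projections $q \in B' \cap \widehat{M}$ increasing to $1$. For all $b \in \cU(B)$, we have
$$\|(1-1_{C'}) \, b \, 1_C\|_{2,\Tr} \leq \|(1-q)1_C\|_{2,\Tr}+\|(1-1_{C'})q\|_{2,\Tr} \; .$$
Choosing first $q$ and then a compact $C'$, we make the right hand side smaller than $\eps|C|^{1/2}$. By \eqref{eq.trace}, the set $L = C'C^{-1}$ has the required property.
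\end{proof}

\section{Uniqueness of Cartan subalgebras and W$^*$-superrigidity}\label{sec.proofs}

A set $\cP$ of probability measures is \emph{tight} if for every $\eps > 0$, there is a compact set that has measure at least $1-\eps$ for all members of $\cP$. A finitely generated linear group need not be discrete in any finite product of groups over local fields. We get around this with the following measure theoretic version of \cite[Lemma 2.1]{BG07}.

\begin{lemma}\label{lem.ring}
Let $\cA$ be a finitely generated integral domain and let $\cP$ be a set of probability measures on $\cA$. Assume that $\vphi_*\cP$ is tight for every injective ring homomorphism $\vphi$ from $\cA$ to $\C$ or to a nonarchimedean local field. Then $\cP$ is tight on the discrete set $\cA$.

If $\cA$ has characteristic zero and contains a transcendental element, the homomorphisms with $\vphi(\cA) \subset \R$ may be omitted from the assumption.
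\end{lemma}
\begin{proof}
We may assume that $\cA$ is infinite. By Noether normalization, after inverting an integer, $\cA$ is integral over a polynomial ring $\cA_0 = D[t_1,\ldots,t_s]$, where $D = \Z[1/m]$ or $D = \F_p[t_0]$. In the first case, let $(\F_v)_{v \in I}$ consist of $\C$ and the fields $\Q_p$ with $p \mid m$. In the second case, take the single field $\F_p((1/t_0))$. Subsets of $D$ that are bounded in every $\F_v$ are finite, and $\prod_v|a|_v \geq 1$ for all nonzero $a \in D$.

The characteristic polynomial of $a \in \cA$ over the fraction field of $\cA_0$ has coefficients in $\cA_0$, and it determines $a$ up to finitely many choices. An embedding $\cA_0 \to \F_v$ has finitely many extensions $\vphi : \cA \to \overline{\F_v}$, each with values in a local field, and the $\vphi(a)$ are the roots of the image of this polynomial. Pushing $\cP$ forward under the coefficients, we may thus assume that $\cA = \cA_0$.

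For a nonzero $P \in \F_v[t_1,\ldots,t_s]$ of degree $d$, let $\|P\|_v$ be the largest absolute value of a coefficient. On the unit polydisc, we have $\log|P|_v \leq \log\|P\|_v+O(d)$. The mean of $\log|P|_v$ for the normalized Haar measure is at least $\log\|P\|_v-O(d)$. In one variable, this follows by factoring $P$, because the mean of $\log|t-a|_v$ is at least $\log^+|a|_v-O(1)$, uniformly in $a \in \overline{\F_v}$. The general case follows by induction on $s$. By Markov's inequality, there is thus a constant $C \geq 1$ such that $|P|_v \geq C^{-d}\|P\|_v$ on at least half of the unit polydisc.

Choose $r_v \in \F_v$ with $|r_v|_v \geq 2C$ and let $\Om_v \subset \F_v^s$ be the polydisc of radius $|r_v|_v$. Evaluation at almost every $t \in \Om_v$ is injective on $\cA_0$. It has nonreal image if $\F_v = \C$ and $s \geq 1$. Given $\eps > 0$, we thus find an $R$ such that for every $v$,
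$$\sup_{\mu \in \cP}\mu(\{P \mid |P(t)|_v > R\}) \leq \eps$$
for all $t \in \Om_v$ outside a set of measure $\eps$. Note that the left hand side is lower semicontinuous in $t$, and hence measurable.

Let $\Sigma$ be the set of $P \in \cA_0$ such that for every $v$, we have $|P|_v \leq R$ on more than half of $\Om_v$. By Fubini's theorem, $\mu(\Sigma) \geq 1-4|I|\eps$ for all $\mu \in \cP$. If $P \in \Sigma$ has degree $d$, then $\|P(r_v \, \cdot)\|_v \leq RC^d$ for all $v$. A nonzero coefficient $a$ of degree $d$ thus satisfies $1 \leq \prod_v|a|_v \leq (2^{-d}R)^{|I|}$. This bounds $d$, and then bounds all coefficients of $P$ in all $\F_v$. So $\Sigma$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
$1 \Rightarrow 2$. Every solvable normal subgroup $\Lambda \lhd \Gamma$ is finite. Otherwise, intersecting $\Lambda$ with the identity component of its Zariski closure, we may assume that this closure is connected. The last nontrivial term of the derived series of $\Lambda$ is then abelian and normal in $\Gamma$. It has a connected closure, so that it is infinite.

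Divide the Zariski closure of $\Gamma$ by its radical, and then by the finite centralizer of the identity component. We obtain a finitely generated integral domain $\cA$ and a homomorphism $\sigma : \Gamma \to \GL(d,\cA)$ such that the Zariski closure of $\sigma(\Gamma)$ has a semisimple identity component. The kernel of $\sigma$ is finite and contains all elements with a finite conjugacy class. So the center of $M = N \rtimes \Gamma$ is contained in $N \rtimes \operatorname{Ker}\sigma$.

For $b = \sum_\ga b_\ga u_\ga \in \cU(B)$, define the probability measure $\mu_b(\ga) = \|b_\ga\|_2^2$ on $\Gamma$. Let $\vphi$ be an embedding of $\cA$ into a local field $\F$. Zariski closures are compatible with field extensions, so that $\vphi(\sigma(\Gamma)) < \GL(d,\F)$ satisfies the assumptions of Section \ref{sec.prelim}. This group grades $M$, and every homogeneous subspace contains a unitary. By Theorem \ref{thm.tight}, the images of the measures $\mu_b$ in $\GL(d,\F)$ form a tight set.

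We apply Lemma \ref{lem.ring} to each matrix entry. Since $\operatorname{Ker}\sigma$ is finite, we find a finite $F \subset \Gamma$ with $\mu_b(F) \geq 1/2$ for all $b \in \cU(B)$. So, $B \prec N$.

$2 \Rightarrow 3$. This is Popa's conjugacy criterion recalled in Section \ref{sec.prelim}.

$3 \Rightarrow 1$. We use the construction of \cite{OP08}. Assume that $\Gamma$ has an infinite abelian normal subgroup. By Malcev's theorem, $\Gamma$ embeds into its profinite completion $X$, and the translation action $\Gamma \actson X$ is free and ergodic. Let $K \lhd X$ be the closure of the abelian normal subgroup and put $\Lambda = \Gamma \cap K$. Let $B \subset L^\infty(X) \rtimes \Gamma$ be the abelian algebra generated by $L^\infty(K\backslash X)$ and $L(\Lambda)$.

Since $\Gamma/\Lambda$ acts freely on $K\backslash X$ and $\Lambda$ is dense in $K$, the algebra $B$ is maximal abelian. It is normalized by the unitaries $u_\ga$, and by all Borel functions $X \to \T$ that transform under $K$ by a character. So $B$ is a Cartan subalgebra. Since $\Lambda$ is infinite, $B \not\prec L^\infty(X)$.
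\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.lattices}]
The lattice $\Gamma$ is infinite and finitely generated. By the Borel density theorem, its abelian normal subgroups lie in the finite center of $G$. So Theorem \ref{thm.main} applies. A Cartan subalgebra of $L(\Gamma)$ would be diffuse, contradicting $B \prec \C$. This proves point 1.

Amplifying Cartan subalgebras, we see that the stable isomorphisms in points 2 and 3 give stable orbit equivalences. For stably orbit equivalent actions, the conclusion of point 2 is the measure equivalence rigidity theorem of \cite{Fur99a}, and the conclusion of point 3 is \cite[Corollary B]{Fur99b}. Finally, $L(\Z^n \rtimes \SL(n,\Z)) \cong L^\infty(\T^n) \rtimes \SL(n,\Z)$, and these actions are not orbit equivalent for distinct $n$ by \cite[Section 5.2]{Zim84}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.type-III}]
Write $\Gamma = E(n,\cA)$ and $\cM = M(n,\cA,\al)$. By \cite[Corollary B]{VV22}, which also classifies the actions $\be(n,\cA,\al)$ up to stable orbit equivalence, it suffices to prove the uniqueness of the Cartan subalgebra. Assume that $B \subset \cM$ is a Cartan subalgebra that is not conjugate to the canonical one. We then have a net $w_i \in \cU(B)$ whose Fourier coefficients tend to $0$ $*$-strongly.

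As in \cite{HV12}, we pass to the continuous core $c(\cM)$. By the proof of \cite[Proposition 3.4]{VV22}, the Maharam extension of $\be(n,\cA,\al)$ is $\R^n \times \widehat{Y}$, where $\Gamma$ acts linearly on $\R^n$ and trivially on $\widehat{Y}$. So $c(\cM) = L^\infty(\R^n \times \widehat{Y}) \rtimes \Gamma$.

The core $c(B) \supset B$ is a Cartan subalgebra of $c(\cM)$ on which the trace is semifinite. By \cite[Lemma 2.1]{HV12}, every finite trace projection is equivalent with a projection in $L^\infty(\R^n \times \widehat{Y})$. Take a nonzero partial isometry $u$ with $u^*u \in c(B)$ and $uu^* = 1_X$, where $X$ has finite measure. Then $B_1 = u \, c(B) \, u^*$ is a Cartan subalgebra of the tracial algebra $M = 1_X \, c(\cM) \, 1_X$. This algebra is graded by $\Gamma$, and its center lies in $M_e = L^\infty(X)$.

Approximating $u$ in $\|\cdot\|_2$ by finite Fourier sums, we see that all Fourier coefficients of the unitaries $uw_iu^* \in B_1$ tend to $0$ in $\|\cdot\|_2$. So the measures $\mu_b(\ga) = \|b_\ga\|_2^2$, $b \in \cU(B_1)$, do not form a tight set on $\Gamma$.

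Let $\vphi : \cA \to \F$ be an embedding, where either $\F$ is nonarchimedean, or $\F = \C$ and $\vphi(\cA) \not\subset \R$. The group $\vphi(\Gamma)$ is Zariski dense in $\SL(n,\F)$. We prove that the grading of $M$ by $\vphi(\Gamma)$ is approximately saturated. Theorem \ref{thm.tight} and Lemma \ref{lem.ring} then give the required contradiction.

We first claim that the closure $\overline{\cA}$ of $\{(a,\vphi(a)) \mid a \in \cA\}$ in $\R \times \F$ contains $\R \times \{0\}$. If $\F$ is nonarchimedean, then for every $\eps > 0$, the subgroup $\{a \in \cA \mid |\vphi(a)| \leq \eps\}$ contains a nonzero integer multiple of each nonzero element of $\cA$. So it is not cyclic, and thus dense in $\R$. If $\F = \C$, the ring $\overline{\cA}$ is not discrete, because $\cA$ has infinite rank. Since $\vphi(\cA) \not\subset \R$, it spans $\R \times \C$ over $\R$. Its identity component is therefore a nonzero ideal of $\R \times \C$. This ideal differs from $\{0\} \times \C$, because $\cA$ is not discrete in $\R$. The claim follows.

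Considering elementary matrices, we get that the closure of the graph of $\vphi : \Gamma \to \SL(n,\F)$ contains $\SL(n,\R) \times \{1\}$. So for every open set $O$ that meets $\vphi(\Gamma)$, the set $\Gamma_O = \{\ga \in \Gamma \mid \vphi(\ga) \in O\}$ is dense in $\SL(n,\R)$.

Take a maximal family of disjoint nonnegligible sets $X_j \subset X$ and elements $\ga_j \in \Gamma_O$ such that the $\ga_jX_j$ are disjoint subsets of $X$. The sets $X' = X \setminus \bigcup_jX_j$ and $X'' = X \setminus \bigcup_j\ga_jX_j$ have sections of equal Lebesgue measure over almost every point of $\widehat{Y}$. If they were nonnegligible, the measure of $gX' \cap X''$ would be a nonzero continuous function of $g \in \SL(n,\R)$, because this group is transitive on $\R^n \setminus \{0\}$. It would then be positive somewhere on $\Gamma_O$, contradicting maximality. So the finite partial sums of $\sum_ju_{\ga_j}1_{X_j}$ provide the elements required in Definition \ref{def.saturated}.
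\end{proof}

\end{document}
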